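# The Rankin–Selberg problem and subconvexity for GL(n) × GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi,\pi'$ be cuspidal automorphic representations of $\mathrm{GL}_n$ over $\mathbb Q$, with $n\ge2$ arbitrary. We improve by a power the classical error term $X^{(n^2-1)/(n^2+1)}$ for the partial sums of the coefficients of $L(s,\pi\times\pi')$. We also prove the subconvex bound $L(\frac12+it,\pi\times\pi')\ll(1+|t|)^{n^2/4-1/12+\varepsilon}$. Both results are unconditional.

## 1. Introduction

Fix $n\ge2$ and unitary cuspidal automorphic representations $\pi,\pi'$ of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$, with any ramification. As usual, their central characters are normalized to be trivial on $\mathbb R_{>0}$. Write the finite part of their Rankin–Selberg $L$-function as
$$L(s,\pi\times\pi')=\sum_{m\ge1}\lambda_{\pi\times\pi'}(m)m^{-s},$$
and put
$$\mathcal E(X)=\sum_{m\le X}\lambda_{\pi\times\pi'}(m)-X\operatorname*{Res}_{s=1}L(s,\pi\times\pi').$$
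Implied constants may depend on $\pi,\pi'$ and on $\varepsilon>0$, whose value may change from line to line.

### Previous results

Landau's method (see [FI]) gives
$$\mathcal E(X)\ll X^{\frac{n^2-1}{n^2+1}+\varepsilon}.\tag{1}$$
The Rankin–Selberg problem asks for a smaller exponent. For $n=2$ and $\pi'=\tilde\pi$ of level one, Huang [H1] replaced the exponent $3/5$ of Rankin and Selberg by $3/5-1/560$. After work of Pal and of Huang [H2], Dasgupta, Leung and Young [DLY] obtained $4/7$. These results use the factorization $\zeta(s)L(s,\mathrm{Sym}^2\pi)$. For general $\pi$ with $n\ge3$, the best known exponent has remained that of (1); see [CS, §2]. To my knowledge the same is true for a general pair of distinct forms on $\mathrm{GL}_2$. Lin and Sun [LS] solved the analogous problem for $\mathrm{GL}_3\times\mathrm{GL}_2$, assuming the Ramanujan conjecture.

The convexity bound is $L(\frac12+it,\pi\times\pi')\ll(1+|t|)^{n^2/4+\varepsilon}$. Subconvexity in $t$ is known for $\mathrm{GL}_2\times\mathrm{GL}_2$ [MV, BJN], for $\mathrm{GL}_3\times\mathrm{GL}_2$ [Mu, LS], and for all standard $L$-functions [Ne]. For a general pair with $n\ge3$, the tensor product is not known to be automorphic, so [Ne] does not apply. The only improvement I know in that generality is the logarithmic one of Soundararajan and Thorner [ST].

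### New results

**Theorem 1.** *For every $n\ge 2$,*
$$\mathcal E(X)\ll X^{\frac{n^2-1}{n^2+1}-\delta_n+\varepsilon},$$
*where $\delta_2=1/685$ and*
$$\delta_n=\frac{2(n-2)}{n(n^2+1)(7n^2-2n+6)}\quad(3\le n\le8),\qquad \delta_n=\frac{2(n-3)}{n(n^2+1)(6n^2-3n+5)}\quad(n\ge9).$$

For $n=3$ the exponent is $4/5-1/945$. For distinct normalized Hecke cusp forms $f,g$ on $\mathrm{SL}_2(\mathbb Z)$, removing $\zeta(2s)$ by Möbius inversion gives
$$\sum_{m\le X}\lambda_f(m)\lambda_g(m)\ll X^{3/5-1/685+\varepsilon}.$$

**Theorem 2.** *For every $n\ge2$ and $t\in\mathbb R$,*
$$L(\tfrac12+it,\pi\times\pi')\ll(1+|t|)^{\frac{n^2}4-\frac1{12}+\varepsilon}.$$

When $n=2$, stronger bounds are known in level one for Theorem 2 and for the case $\pi'=\tilde\pi$ of Theorem 1.

Both theorems follow from an analogue of van der Corput's $k$-th derivative test. Throughout, $d=n(n-1)/2$.

**Theorem 3.** *Fix $k\ge2$ and put $\kappa=2^k-2$. Fix a smooth real function $f$ on $(0,\infty)$ such that $f'',\dots,f^{(k)}$ have no zeros. Let $V$ range over a bounded subset of $C_c^\infty(0,\infty)$. If $T\ge2$, $0<Q\le T$ and $M=T^dQ^n$, then*
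$$\sum_m\lambda_{\pi\times\pi'}(m)V(m/M)\,e^{iTf((m/M)^{1/n})}\ll T^\varepsilon M\,(T/Q^k)^{1/\kappa}.$$

### The method

As in Huang [H1] (compare [FI, §4]), we pass to a dual exponential sum. Our treatment of this sum has a parallel in his, which uses a factor $\zeta(s)$ to expose a variable $\ell$ with coefficient 1. Van der Corput's method applies to that variable. When $\ell$ is short he uses the $\mathrm{GL}_3$ delta method, for which no substitute is known in general rank.

Every $L(s,\pi\times\pi')$ has a similar variable. It runs over the multiples $\ell v$ of a lattice vector $v$ in the theta series of the Rankin–Selberg integral, and in level one it produces the factor $\zeta(ns)$. It is usually too short to be useful. However, in a narrow cone the lattice splits into long progressions that are *almost* radial. Along these progressions the phase is a small perturbation of the phase in $\ell$, but it is now an operator. We show that van der Corput's method survives this loss of commutativity.

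I borrow Kostant's filtration argument [Ko], the averaging of evaluation functionals from Bernstein and Reznikov [BR], and the microlocal view of representations from [NV, Ne].

## 2. Standard facts

### 2.1. The L-function

The function $L(s,\pi\times\pi')$ converges absolutely for $\Re s>1$. It is holomorphic except for a simple pole at $s=1$ when $\pi'\cong\tilde\pi$. It has polynomial growth in vertical strips and a functional equation of degree $n^2$; see [Co]. Moreover
$$\lambda_{\pi\times\tilde\pi}(m)\ge0,\qquad|\lambda_{\pi\times\pi'}(m)|^2\le\lambda_{\pi\times\tilde\pi}(m)\lambda_{\pi'\times\tilde\pi'}(m).\tag2$$
Brumley's appendix to [ST] gives these inequalities for the coefficients of $\log L$, including at ramified primes. Exponentiating and applying Cauchy–Schwarz gives (2). By the Wiener–Ikehara theorem,
$$\sum_{m\le y}|\lambda_{\pi\times\pi'}(m)|\ll y\qquad(y>0).\tag3$$
In particular Theorem 3 is trivial for $Q<1$.

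### 2.2. Whittaker functions

Let $G=\mathrm{GL}_n(\mathbb R)$ act on row vectors. Let $P$ be the stabilizer of $\mathbf e=(0,\dots,0,1)$, and let $N$ be the upper unipotent group with its standard character $\psi$. Write $E_{ij}$ for the matrix units.

Identify smooth vectors of $\pi_\infty$ with their Whittaker functions. By [JS, Bar], the invariant norm is $\|W\|^2=\int_{N\backslash P}|W|^2dp$, where $dp$ is right invariant. Restriction to $P$ identifies the Hilbert space of $\pi_\infty$ with $L^2(N\backslash P,\psi)$.

Fix a nonzero factorizable Whittaker function $W_{\rm fin}$ of $\pi$ at the finite places. Let $\varphi_W$ be the cusp form with Whittaker function $W\otimes W_{\rm fin}$, viewed on $\mathcal X=\mathrm{GL}_n(\mathbb Q)\backslash\mathrm{GL}_n(\mathbb A)^1$. Put $\Delta=1-\sum E_{ij}^2$. Schur's lemma, the boundedness of cusp forms and the closed graph theorem give, for some $j_0$,
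$$\|\varphi_W\|_2\asymp\|W\|,\qquad\|\varphi_W\|_\infty\ll\|\Delta^{j_0}W\|.\tag4$$
On $\pi_\infty$, the operator $\Delta$ differs by a scalar from the Casimir operator of $\mathrm O(n)$. Each $\mathrm O(n)$-type occurs with multiplicity at most its dimension. Since $\dim\mathrm O(n)=d$, Weyl's law on $\mathrm O(n)$ gives
$$\operatorname{rank}\mathbf 1_{[0,Y^2]}(\Delta)\ll Y^d\qquad(Y\ge1).\tag5$$
Put $\sigma=\tilde\pi'$. We use the notation $W'$, $W'_{\rm fin}$, $\varphi'_{W'}$ for $\sigma$.

### 2.3. Unfolding

Let $\Phi$ be the indicator function of a coset of $q\widehat{\mathbb Z}^n$ in $\mathbb A_{\rm fin}^n$, where $q\in\mathbb N$. Define $\lambda_0(m)$ for $m\in\mathbb Q_{>0}$ by
$$\sum_m\lambda_0(m)m^{-s}=\int_{N(\mathbb A_{\rm fin})\backslash\mathrm{GL}_n(\mathbb A_{\rm fin})}W_{\rm fin}(g)\overline{W'_{\rm fin}(g)}\,\Phi(\mathbf eg)|\det g|^s\,dg.$$
By [JS, JPSS], this series is $L(s,\pi\times\pi')$ times a finite Dirichlet series indexed by positive rationals. Also $L(s,\pi\times\pi')$ is a finite linear combination of such series. Thus $\lambda_0$ satisfies (3), and **it suffices to prove Theorem 3 for $\lambda_0$.**

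For families of smooth vectors $W_w,W'_w$ indexed by $w\in\mathbb R^n\setminus\{0\}$, and suitably normalized measures,
$$\int_{\mathcal X}\sum_{v\in\mathbb Q^n\setminus\{0\}}\Phi(vx_{\rm fin})\,\varphi_{W_{vx_\infty}}(x)\overline{\varphi'_{W'_{vx_\infty}}(x)}\,dx=\sum_m\lambda_0(m)\int_{\substack{g\in N\backslash G\\|\det g|=m}}W_{\mathbf eg}(g)\overline{W'_{\mathbf eg}(g)}.\tag6$$
The measures on the sets $|\det g|=y$ disintegrate $dg$ with respect to $dy/y$.

This is the usual Rankin–Selberg unfolding. First unfold to $P(\mathbb Q)\backslash\mathrm{GL}_n(\mathbb A)^1$. Then apply Parseval's identity for the Fourier–Whittaker expansion on each left $P(\mathbb A)^1$-orbit. The vector $\mathbf eg$ is constant on each orbit, so the dependence on $w$ is harmless. We use (6) for nonnegative integrands and for smooth compactly supported families. In the second case it converges absolutely by (4) and Siegel's mean value formula.

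### 2.4. Semiclassical calculus

Put $\hbar=1/T$, and let $\mathrm{Op}$ denote $\hbar$-Weyl quantization on $L^2(\mathbb R^d)$. Let $\mathcal S$ be the class of functions on $\mathbb R^{2d}$, depending on $\hbar$ and on parameters in a compact box, whose derivatives of every order in phase space and in the parameters are bounded uniformly in $\hbar$.

Let $\Psi$ consist of the families $\mathrm{Op}(a)$ with $a\in\mathcal S$, plus remainders that are $O(\hbar^\infty)$ together with all parameter derivatives. All operator estimates are in operator norm. We use the following facts [Zw, Chapters 4 and 11], [BoR].

**(a)** Elements of $\Psi$ are uniformly bounded. The class is closed under products, adjoints, and differentiation or integration in parameters. We have
$$\mathrm{Op}(a)\mathrm{Op}(a')=\mathrm{Op}(aa')+O(\hbar),\qquad\tfrac i\hbar[\mathrm{Op}(a),\mathrm{Op}(a')]=\mathrm{Op}(\{a,a'\})+O(\hbar).$$
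The product is $O(\hbar^\infty)$ if the supports are a fixed positive distance apart.

**(b)** (Egorov.) For real $h\in\mathcal S$, conjugation by $e^{i\mathrm{Op}(h)/\hbar}$ preserves $\Psi$. Up to $O(\hbar)$, it transports symbols by the Hamiltonian flow of $h$.

Parameters cause no difficulty in (b). The transport equations depend smoothly on them, and each derivative of a remainder costs only a fixed power of $\hbar^{-1}$.

For $H=\mathrm{Op}(h)$ and a parameter derivative $\partial$, Duhamel's formula gives
$$\tfrac\hbar i\,e^{-iH/\hbar}\,\partial e^{iH/\hbar}=\int_0^1e^{-isH/\hbar}(\partial H)e^{isH/\hbar}\,ds.$$
Together with (a) and (b), this yields:

**(c)** If $U$ is a finite product of operators $e^{i\mathrm{Op}(h)/\hbar}$ with real $h\in\mathcal S$, then $\frac\hbar iU^*\partial U\in\Psi$. In particular, all parameter derivatives of $\frac\hbar iU^*\partial U$ are uniformly bounded.

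## 3. The Kirillov model at scale T

Let $B\subset P$ be the lower triangular subgroup of $\mathrm{GL}_{n-1}(\mathbb R)$. It is an open subset of full measure in $N\backslash P$, on which $dp$ is a right Haar measure $db$. Write each element of the identity component as a unipotent matrix times the exponential of a diagonal matrix. This identifies that component with $\mathbb R^d$, and $db$ with Lebesgue measure.

Put $\mathbf t=\operatorname{diag}(T^{n-1},\dots,T,1)$, so that $\det\mathbf t=T^d$. For a suitable $c_T>0$, the map
$$W\longmapsto\big(b\mapsto c_TW(\mathbf tb)\big)$$
is unitary. We use it to realize **both** $\pi_\infty$ and $\sigma_\infty$ on $L^2(B)$, and we drop the subscript $\infty$. Operators on the subspace $L^2(\mathbb R^d)$ are extended by zero. The next two lemmas apply equally to $\sigma$.

**Lemma 4.** *For $Y\in\mathfrak{gl}_n(\mathbb R)$, the operator $\frac\hbar i\,d\pi(Y)$ acts on smooth vectors as a differential operator $D_Y$ on $B$. It is a finite sum of terms $\hbar^j\mathcal L$, where $j\ge0$ and $\mathcal L$ has order at most $j$ and smooth coefficients independent of $\hbar$. Every element of $C_c^\infty(B)$ is a smooth vector.*

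*Proof.* Give $E_{ij}$ weight $i-j+1$. Let $\mathcal F_l$ be the span of the products of total weight at most $l$ in the enveloping algebra $\mathcal U$. Reordering a product of weight $l$ changes it by an element of $\mathcal F_{l-1}$.

Let $\mathcal I=\sum_{Y\in\mathfrak n}(Y-d\psi(Y))\mathcal U$, so that $(uW)(1)=0$ for $u\in\mathcal I$. Moving factors from $\mathfrak n$ to the left shows that $\mathcal F_{-1}\subset\mathcal I$. Consider the graded ring
$$\mathcal R=\mathbb C[E_{ij}]/(Y-d\psi(Y):Y\in\mathfrak n)=\mathbb C[E_{ij}:i\ge j].$$
Its part of weight $l$ maps onto $(\mathcal F_l+\mathcal I)/(\mathcal F_{l-1}+\mathcal I)$.

Let $z_l$ be the sum of the principal $l\times l$ minors of $(E_{ij})$. It has weight $l$, and its symmetrization is central in $\mathcal U$. In $\mathcal R$, the superdiagonal entries are nonzero constants and the entries above them vanish. Hence $z_l$ is a nonzero multiple of $E_{n,n-l+1}$ plus a polynomial in the first $n-1$ rows and the last-row entries of smaller weight. So $\mathcal R$ is generated by $z_1,\dots,z_n$ and the $E_{ij}$ with $j\le i<n$.

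The centre acts by scalars. Induction on the weight therefore gives
$$(E_{ij}W)(1)=\sum_uc_u\,(uW)(1),\tag7$$
with finitely many constants $c_u$ depending only on $\pi,i,j$. Here $u=E_{i_1j_1}\cdots E_{i_rj_r}$ is a monomial in $\operatorname{Lie}B$, and
$$r+h\le i-j+1,\qquad\text{where }h=\sum_\nu(i_\nu-j_\nu).$$

Apply (7) to $\pi(\mathbf tb)W$, and use $\mathbf tE_{ij}\mathbf t^{-1}=T^{j-i}E_{ij}$. This gives
$$\hbar\,\partial_sW(\mathbf te^{sE_{ij}}b)\big|_{s=0}=\sum_uc_u\,\hbar^{\,i-j+1-h}\,\mathcal L_u[W(\mathbf t\,\cdot)](b),$$
where $\mathcal L_u$ is a right-invariant differential operator on $B$ of order $r$. Since $be^{sY}=e^{s\operatorname{Ad}(b)Y}b$, the first assertion follows.

The operator $\frac\hbar id\pi(Y)$ is essentially self-adjoint on smooth vectors. Integration by parts shows that $C_c^\infty(B)$ lies in the domain of its closure and is preserved by it. A common invariant domain of all the generators consists of smooth vectors. ∎

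For $\theta\in\mathbb R^{n-1}$ put $g_\theta=\exp(\sum_{j<n}\theta_jE_{nj})$, so that $\mathbf eg_\theta=(\theta,1)$.

**Lemma 5.** *Fix $a\in C_c^\infty(\mathbb R^{2d})$. There are real $h_1,\dots,h_{n-1}\in\mathcal S$ and $\varepsilon_0>0$ such that $\Gamma_\theta=\exp(\frac i\hbar\mathrm{Op}(\sum\theta_jh_j))$ satisfies*
$$\pi(g_\theta)^{-1}\mathrm{Op}(a)=\Gamma_\theta^*\mathrm{Op}(a)+O(\hbar)\qquad(|\theta|\le\varepsilon_0).$$

*Proof.* The operator $D_{E_{nj}}$ is symmetric, so its Weyl symbol is real. Let $h_j$ be this symbol times a fixed real cutoff equal to 1 on the 2-neighbourhood of $\operatorname{supp}a$. Then $h_j\in\mathcal S$ by Lemma 4. Put $h=\sum\theta_jh_j$, $H=\mathrm{Op}(h)$ and $D=\sum\theta_jD_{E_{nj}}$.

Solve $\partial_sa_s=-\{h,a_s\}$ with $a_0=a$. If $\varepsilon_0$ is small, $a_s$ is supported in the 1-neighbourhood of $\operatorname{supp}a$ for $0\le s\le1$. Choose $\chi_1\in C_c^\infty(\mathbb R^d)$ equal to 1 on the projection of the 2-neighbourhood, and put $A_s=\chi_1\mathrm{Op}(a_s)$.

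The range of $A_s$ consists of smooth vectors. By (a), $A_s=\mathrm{Op}(a_s)+O(\hbar^\infty)$ and $DA_s=HA_s+O(\hbar^\infty)$. Therefore
$$\partial_s\big(\pi(g_{s\theta})A_s\Gamma_{s\theta}^*\big)=\pi(g_{s\theta})\Big(\tfrac i\hbar(DA_s-A_sH)+\partial_sA_s\Big)\Gamma_{s\theta}^*=O(\hbar).$$
The same bound holds for $\partial_s(\Gamma_{s\theta}A_s\Gamma_{s\theta}^*)$. So both $\pi(g_\theta)^{-1}A_0$ and $\Gamma_\theta^*A_0$ equal $A_1\Gamma_\theta^*+O(\hbar)$. ∎

## 4. Van der Corput's method for operators

We begin with a first derivative test.

**Lemma 6.** *Let $U(x)$ be a smooth unitary family on an interval of length at most 1. Suppose that $U'=i\lambda UK$, where $\|K\|,\|K'\|,\|K^{-1}\|\le C$. If $0<\lambda\le R/C$, then $\|\sum_jU(j/R)\|\ll_CR/\lambda$. The sum is over the integers $j$ with $j/R$ in the interval.*

*Proof.* Euler–Maclaurin summation and the Fourier series of the sawtooth function give
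$$\sum_jU(j/R)=R\int U\,dx-\sum_{\nu\ne0}\frac\lambda{2\pi\nu}\int e^{2\pi i\nu Rx}UK\,dx+O(1).$$
Now $(e^{2\pi i\nu Rx}U)'=ie^{2\pi i\nu Rx}U\,(2\pi\nu R+\lambda K)$. The inverse of the last factor, and the derivative of that inverse, are $O(1/\lambda)$ if $\nu=0$ and $O(1/(|\nu|R))$ otherwise. Integration by parts bounds the sum by $O(R/\lambda+\lambda/R+1)=O(R/\lambda)$. ∎

Write points near $\mathbf e$ as $w=\rho(\theta,1)$. Fix a smooth positive function $y(b)$ on $\mathbb R^d$ that is constant outside a compact set. Let $\Gamma_\theta,\Gamma'_\theta$ be two families of the form in Lemma 5. With $f$ and $k$ as in Theorem 3, put
$$U(w)=\Gamma_\theta'^*\,e^{-if(\rho y)/\hbar}\,\Gamma_\theta,\tag8$$
where the middle factor is a multiplication operator.

**Proposition 7.** *There is $\varepsilon_1>0$ with the following property. If $|w-\mathbf e|\le\varepsilon_1$, $|v-\mathbf e|\le\varepsilon_1$, $1\le R\le T$, and $I\subset[0,\varepsilon_1R]$ is an interval of integers, then*
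$$\Big\|\sum_{j\in I}U(w+jv/R)\Big\|\ll T^\varepsilon R\,(T/R^k)^{1/\kappa}.$$

*Proof.* **The differenced phases.** Put $U_0(x)=U(w+xv)$. For $1\le r\le k-1$ define
$$U_r(x;\eta_1,\dots,\eta_r)=U_{r-1}(x)^*\,U_{r-1}(x+\eta_r),$$
where the variables $\eta_1,\dots,\eta_{r-1}$ are suppressed on the right. Let $J_r=\frac\hbar iU_r^*\partial_xU_r$ for $r\ge0$. By (c), all derivatives of $J_r$ in $(w,v,x,\eta)$ are bounded uniformly in $\hbar$ near the point $(\mathbf e,\mathbf e,0,0)$.

If some $\eta_i$ vanishes, then $U_r=1$ and $J_r=0$. Hence
$$J_r=\eta_1\cdots\eta_rK_r,\qquad K_r=\int_{[0,1]^r}(\partial_{\eta_1}\cdots\partial_{\eta_r}J_r)(x;s_1\eta_1,\dots,s_r\eta_r)\,ds,$$
and $K_r$ is bounded together with its derivatives. Direct differentiation gives
$$J_r=J_{r-1}(x+\eta_r)-U_r^*J_{r-1}(x)U_r,\qquad\partial_{\eta_r}U_r=\tfrac i\hbar U_rJ_{r-1}(x+\eta_r).$$
At $\eta_r=0$, the $\eta_r$-derivative of $U_r^*J_{r-1}(x)U_r$ is $\frac i\hbar[J_{r-1}(x),J_{r-1}(x)]=0$. Thus $\partial_{\eta_r}J_r|_{\eta_r=0}=\partial_xJ_{r-1}$, and by induction
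$$K_r|_{\eta=0}=\partial_x^rJ_0.$$

When $w=v=\mathbf e$, we have $\theta=0$ along the whole line, so $U_0(x)=e^{-if((1+x)y)/\hbar}$. At the point $(\mathbf e,\mathbf e,0,0)$, the operator $K_r$ is therefore multiplication by $-y^{r+1}f^{(r+1)}(y)$. This function is bounded away from zero. Since $K_r$ is uniformly Lipschitz, $\|K_r^{-1}\|\ll1$ on a neighbourhood of that point which is independent of $\hbar$. Choose $\varepsilon_1$ accordingly for all $r\le k-1$.

For positive integers $h_1,\dots,h_r$, put
$$S_r(h)=\frac1R\Big\|\sum_{j:\ j,\ j+h_1+\dots+h_r\in I}U_r(j/R;h_1/R,\dots,h_r/R)\Big\|.$$
The sum is empty unless $\sum h_i\le\varepsilon_1R$. Apply Lemma 6 with $\lambda=Th_1\cdots h_r/R^r$. For a small fixed $c\in(0,1)$ it gives
$$S_r(h)\ll\frac{R^r}{Th_1\cdots h_r}\qquad\text{whenever }h_1\cdots h_r\le cR^{r+1}/T.\tag9$$

**Differencing.** For unitary operators $G_j$ on an interval of $O(R)$ integers, and an integer $1\le H\ll R$, we have
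$$\Big\|\sum_jG_j\Big\|^2\ll\frac{R^2}H+\frac RH\sum_{1\le h<H}\Big\|\sum_jG_j^*G_{j+h}\Big\|.$$
This is van der Corput's inequality for the vectors $G_ju$ with $\|u\|=1$. Its usual proof, by averaging over $H$ shifts and applying Cauchy–Schwarz, works in any Hilbert space. Take $r=k-1$. Iterating the inequality, with Cauchy–Schwarz at each step, gives
$$S_0\ll\sum_{i=1}^rH_i^{-1/2^i}+\Big(\frac1{H_1\cdots H_r}\sum_{1\le h_i<H_i}S_r(h)\Big)^{1/2^r}\tag{10}$$
for any integers $1\le H_i\ll R$.

Suppose first that $T\ge R^{k-2+2^{2-k}}$. This always holds when $k=2$. Define $H$ by $H^{2^r-1}=cR^k/T$. If $H<1$, the proposition is trivial. Otherwise take $H_i=\lceil H^{2^{i-1}}\rceil$. Our assumption gives $H^{2^{r-1}}\le R$, and (9) applies to every term of (10). The average in (10) is then $O(T^\varepsilon/R)$. Hence
$$S_0\ll H^{-1/2}+T^\varepsilon R^{-1/2^r}\ll T^\varepsilon H^{-1/2}\ll T^\varepsilon(T/R^k)^{1/\kappa}.$$

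If instead $T<R^{k-2+2^{2-k}}$, then $k\ge3$ and
$$(T/R^{k-1})^{1/(2^{k-1}-2)}\le(T/R^k)^{1/(2^k-2)}.$$
The result then follows by induction on $k$. ∎

## 5. Proof of Theorem 3

We may assume $1\le Q\le T$, and we work with the coefficients $\lambda_0$ of §2.3. Let $I_0\subset(0,\infty)$ be a compact interval containing the supports of all the $V$. Put $E=(T/Q^k)^{1/\kappa}$. Since $k\le\kappa$, we have $E\ge1/Q\ge\hbar$.

### Step 1. Test vectors

Choose a real $\chi\in C_c^\infty(\mathbb R^d)$ such that $\det b$ takes every value in $I_0$ on the set where $\chi(b)\neq0$. Choose $y(b)$ as in §4, equal to $(\det b)^{1/n}$ on $\operatorname{supp}\chi$. Choose a nonnegative $\beta\in C_c^\infty(\mathbb R^d)$ with integral $(2\pi)^d$. Put
$$e_\xi(b)=\chi(b)e^{i\xi\cdot b/\hbar},\qquad Z=(2\pi\hbar)^{-d}\int\beta(\xi)\langle\,\cdot\,,e_\xi\rangle e_\xi\,d\xi=\chi\,\beta(-i\hbar\partial)\,\chi.$$
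Then $Z\in\Psi$ is self-adjoint.

For $\rho\in[\frac12,2]$, the Hamiltonian flow of $f(\rho y(b))$ moves points a bounded distance in unit time. Choose $a\in C_c^\infty(\mathbb R^{2d})$ equal to 1 near all images of $\operatorname{supp}\chi\times\operatorname{supp}\beta$ under these flows for times in $[-1,1]$.

Lemma 5, applied to $\pi$ and to $\sigma$, gives families $\Gamma_\theta$ and $\Gamma'_\theta$ with a common $\varepsilon_0$. Define $U$ by (8). Take $\varepsilon_1\le\min(\varepsilon_0,\frac12)$ as in Proposition 7. Finally choose a smooth $\alpha\ge0$ with $\alpha(\mathbf e)>0$, supported in the ball $\mathcal B=\{|w-\mathbf e|\le\varepsilon_1/4\}$.

Let $\omega(z)\,dz/z$ be the image of the measure
$$\alpha(w)\chi(b)^2(\det b)^{-1}\,db\,\frac{d\rho}\rho\,d\theta$$
under $z=\rho^n\det b$. The function $\omega$ is smooth, independent of $T$ and $Q$, and positive on $I_0$. Put $V_1=V/\omega$ and $F(z)=V_1(z)e^{iTf(z^{1/n})}$. For $w=\rho(\theta,1)\in\mathcal B$ define
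$$W_{w,\xi}=\pi(g_\theta)^{-1}e_\xi,\qquad W'_{w,\xi}=\sigma(g_\theta)^{-1}\big(\overline{F(\rho^ny^n)}\,e_\xi\big).$$
By Lemma 4 these are smooth vectors, and uniformly for $\xi\in\operatorname{supp}\beta$,
$$\|\Delta^jW_{w,\xi}\|+\|\Delta^jW'_{w,\xi}\|\ll_jT^{2j}.\tag{11}$$
Here $\Delta$ acts through $\pi$ and $\sigma$ respectively.

Define
$$\mathcal A_w=(2\pi\hbar)^{-d}\int\beta(\xi)\langle\,\cdot\,,W_{w,\xi}\rangle W'_{w,\xi}\,d\xi=\sigma(g_\theta)^{-1}\,\overline{F(\rho^ny^n)}\,Z\,\pi(g_\theta).$$
By (a), (b) and the choice of $a$, left multiplication by $\mathrm{Op}(a)$ changes each of $Z$ and $\overline{F(\rho^ny^n)}Z$ by $O(\hbar)$. Lemma 5 and its adjoint now give
$$\mathcal A_w=U(w)C(w)+O(\hbar),\qquad C(w)=\Gamma_\theta^*\,\overline{V_1(\rho^ny^n)}\,Z\,\Gamma_\theta\in\Psi.\tag{12}$$
In particular $C(w)$ is bounded and Lipschitz in $w$, uniformly in $T$.

### Step 2. The sum as an average of operator sums

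For $x\in\mathcal X$, let
$$\Lambda_x=\{vx_\infty:v\in\mathbb Q^n,\ vx_{\rm fin}\in q\widehat{\mathbb Z}^n\}.$$
This is a lattice of covolume $q^n$. The set $\Lambda_x^\Phi=\{vx_\infty:v\in\mathbb Q^n,\ \Phi(vx_{\rm fin})=1\}$ is a coset of it.

Every $g\in G$ with $\mathbf eg=Qw$ can be written $g=Q\rho\,p\,g_\theta$ with $p\in P$. Up to a fixed constant, the measure on $N\backslash G$ is $|\det p|^{-1}dp\,\frac{d\rho}\rho\,d\theta$. If $p=\mathbf tb$ with $b\in\operatorname{supp}\chi$, then $\det p=T^d\det b$ and $\det g=M\rho^n\det b$.

Apply (6) to the families $\alpha(w)W_{w,\xi}$ and $W'_{w,\xi}$, with $w=vx_\infty/Q$. For each $\xi$ it gives
$$\int_{\mathcal X}\sum_{w\in Q^{-1}\Lambda_x^\Phi}\alpha(w)\,\varphi_{W_{w,\xi}}(x)\overline{\varphi'_{W'_{w,\xi}}(x)}\,dx=c_0T^{-d}\sum_m\lambda_0(m)F(m/M)\omega(m/M),\tag{13}$$
where $c_0>0$ is constant. The last sum is exactly the sum in Theorem 3, with $\lambda_0$ as coefficients. Call it $\mathscr S$.

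Put $T_1=T^{1+\varepsilon}$, and let $\Pi=\mathbf 1_{[0,T_1^2]}(\Delta)$ on $\pi$. Define $u_x$ in the range of $\Pi$ by $\varphi_{\Pi W}(x)=\langle W,u_x\rangle$. Define $u'_x$ in the same way for $\sigma$. By (4) and (11), uniformly in $x$,
$$\varphi_{W_{w,\xi}}(x)=\langle W_{w,\xi},u_x\rangle+O(T^{-\infty}),$$
and likewise for $\sigma$. The values themselves are polynomially bounded in $T$. By Siegel's formula, the inner sum in (13) has $O(Q^n)$ terms on average.

Integrating (13) against $(2\pi\hbar)^{-d}\beta(\xi)\,d\xi$ therefore gives
$$c_0\mathscr S=\int_{\mathcal X}\langle u'_x,\Sigma_xu_x\rangle\,dx+O(1),\qquad\Sigma_x=\sum_{w\in Q^{-1}\Lambda_x^\Phi}\alpha(w)\mathcal A_w.$$
Hence
$$|\mathscr S|\ll1+\int_{\mathcal X}\|\Sigma_x\|\,d\mu(x),\qquad d\mu=(\|u_x\|^2+\|u'_x\|^2)\,dx.\tag{14}$$

### Step 3. The mass of μ in the cusp

Let $\nu_r(x)$ be the number of nonzero vectors of length at most $r$ in the dual lattice $\Lambda_x^*$. We claim that
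$$\mu(\mathcal X)\ll T_1^d,\qquad\int\nu_r\,d\mu\ll r^nT_1^d\quad(r>0).\tag{15}$$
We have $\|u_x\|^2=\sum_W|\varphi_W(x)|^2$, summed over an orthonormal basis of the range of $\Pi$. So (4) and (5) give the first bound. For the second, it suffices to show that
$$\int_{\mathcal X}\nu_r(x)|\varphi_W(x)|^2\,dx\ll r^n\|W\|^2,\tag{16}$$
since the same argument applies to $\sigma$.

Substitute $x\mapsto{}^tx^{-1}$. The form $\varphi_W({}^tx^{-1})$ lies in $\tilde\pi$. Its finite Whittaker function is fixed. Its archimedean Whittaker function $\check W$ satisfies $\|\check W\|\asymp\|W\|$, by (4). The function $\nu_r$ becomes the number of nonzero $v\in\mathbb Q^n$ with $vx_{\rm fin}\in q^{-1}\widehat{\mathbb Z}^n$ and $|vx_\infty|\le r$.

Apply (6), using $G=\mathbb R_{>0}\cdot P\cdot\mathrm{SO}(n)$. The left side of (16) becomes a constant times
$$\int_{\mathrm{SO}(n)}\int_{N\backslash P}|\check W(pg)|^2\,|\det p|^{-1}\sum_{m\le r^n|\det p|}\check\lambda_0(m)\,dp\,dg,$$
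where $\check\lambda_0$ is a fixed sequence as in §2.3. By (3) the inner sum is $O(r^n|\det p|)$. This proves (16), and hence (15).

Let $\varrho(x)$ be the covering radius of $\Lambda_x$. The covolume is at least 1, so $\varrho\ge\frac12$. By the transference theorem [Ban], $\Lambda_x^*$ has a nonzero vector of length at most $n/\varrho(x)$. Thus (15) gives $\mu\{\varrho>Y\}\ll Y^{-n}T_1^d$. Since $n\ge2$,
$$\int\varrho\,d\mu\ll T_1^d.\tag{17}$$

### Step 4. Almost radial progressions

Suppose that $\varrho=\varrho(x)\le\varepsilon_1Q$. Choose $v_0\in\Lambda_x$ within distance $\varrho$ of $(\varrho/\varepsilon_1)\mathbf e$. Put
$$v=\varepsilon_1v_0/\varrho,\qquad R=\varepsilon_1Q/\varrho.$$
Then $|v-\mathbf e|\le\varepsilon_1$, $1\le R\le T$, and $v/R=v_0/Q$.

Split $Q^{-1}\Lambda_x^\Phi$ into classes modulo $\mathbb Zv/R$. A class that meets $\mathcal B$ does so in a progression $\{w+jv/R:0\le j\le J\}$ with $J\le\varepsilon_1R$. Such a class has at least $R$ points in the ball of radius 4 about the origin. That ball contains $O(Q^n)$ points in all, because $\varrho\le Q$. So $O(Q^n/R)$ classes meet $\mathcal B$.

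On each progression insert (12), remove $\alpha(w)C(w)$ by partial summation, and apply Proposition 7. This gives
$$\|\Sigma_x\|\ll Q^n\big(T^\varepsilon(T/R^k)^{1/\kappa}+\hbar\big)\ll T^\varepsilon Q^nE\,\varrho(x).$$
By (17), these $x$ contribute $O(T^\varepsilon Q^nE\,T_1^d)$ to (14).

Suppose now that $\varrho(x)>\varepsilon_1Q$. Take a nonnegative Schwartz majorant of $\mathbf 1_{\mathcal B}$ whose Fourier transform is supported in the unit ball. Poisson summation and the bound $\|\mathcal A_w\|\ll1$ give
$$\|\Sigma_x\|\ll Q^n(1+\nu_{1/Q}(x))\ll Q^n\,\nu_{n/(\varepsilon_1Q)}(x).$$
By (15), these $x$ contribute $O(T_1^d)$. This is acceptable because $Q^nE\ge1$.

Altogether $\mathscr S\ll T^\varepsilon T^dQ^nE=T^\varepsilon ME$. This proves Theorem 3. ∎

## 6. Proof of Theorem 2

Let $T=|t|$ be large. The approximate functional equation [IK, Theorem 5.3], Stirling's formula and a dyadic partition of unity give
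$$L(\tfrac12+it,\pi\times\pi')\ll T^\varepsilon\Big(1+\sup_{M\le T^{n^2/2+\varepsilon}}\sup_VM^{-1/2}\Big|\sum_m\lambda_{\pi\times\pi'}(m)m^{-it}V(m/M)\Big|\Big),$$
where $V$ lies in a bounded subset of $C_c^\infty(0,\infty)$.

Write $M=T^dQ^n$, so that $Q\le T^{1/2+\varepsilon}$. Apply Theorem 3 with $k=3$ and $f(x)=-\operatorname{sgn}(t)\,n\log x$. The supremum is
$$\ll T^\varepsilon M^{1/2}(T/Q^3)^{1/6}=T^{\frac d2+\frac16+\varepsilon}Q^{\frac{n-1}2}\ll T^{\frac{n^2-1}4+\frac16+\varepsilon}=T^{\frac{n^2}4-\frac1{12}+\varepsilon}.\qquad∎$$

## 7. Proof of Theorem 1

Take $k=5$ if $n=2$, $k=4$ if $3\le n\le8$, and $k=3$ if $n\ge9$. Put $D=n^2$ and
$$\tau=\frac{2(n\kappa-k)}{n\big(\kappa(n^2+1)+2-k(n+1)\big)}.$$
Direct calculation shows that $1-\tau=\frac{n^2-1}{n^2+1}-\delta_n$ and $\tau<2/n^2$. For $T_0\asymp X^\tau$ we have
$$T_0^{(D-1)/2}\big(T_0^{1-k(n+1)/2}X^{k/n}\big)^{1/\kappa}\asymp X/T_0.\tag{18}$$

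**Smoothing.** Write $\lambda=\lambda_{\pi\times\pi'}$ and $S(X)=\sum_{m\le X}\lambda(m)$. Let $r_0$ be the residue of the $L$-function at $s=1$. Choose a nonnegative $\phi\in C_c^\infty(0,1)$ of integral 1, and put $\hat\phi(s)=\int\phi(z)e^{sz}dz$. Then
$$S^\sharp(X):=\int\phi(z)S(Xe^{z/T_0})\,dz=\frac1{2\pi i}\int_{(2)}L(s,\pi\times\pi')X^s\hat\phi(s/T_0)\frac{ds}s.$$
Move the contour to $s=-\varepsilon+it$. The residues contribute $r_0X+O(X/T_0)$. Bounded $t$ and the range $|t|>T_0X^\varepsilon$ contribute $O(1)$.

Split the rest smoothly into dyadic pieces $T/2\le|t|\le2T$. We treat $t>0$, as the other sign is symmetric.

**The dual sum.** The functional equation and Stirling's formula give
$$L(-\varepsilon+it,\pi\times\pi')=t^{D(1/2+\varepsilon)}c_1^{-it}(t/e)^{-iDt}g(t)\sum_m\frac{\overline{\lambda(m)}}{m^{1+\varepsilon-it}},$$
where $c_1>0$ is constant and $g^{(j)}(t)\ll_jt^{-j}$. Put $M=c_1T^D/X$. The $m$-th integral has phase $t\log(mX/c_1)-Dt\log(t/e)$. Its stationary point is $t_m=T(m/M)^{1/D}$, and its value there is $Dt_m$.

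By integration by parts, the terms with $t_m\notin[T/4,4T]$ contribute $O(1)$ in total. Stationary phase applied to the other terms bounds the dyadic piece by
$$\ll1+\frac{T^{(D-1)/2}}M\Big|\sum_m\lambda(m)V(m/M)e^{-iDT(m/M)^{1/D}}\Big|,$$
with $V$ in a bounded subset of $C_c^\infty(0,\infty)$.

Here $Q=(M/T^d)^{1/n}\asymp T^{(n+1)/2}X^{-1/n}$. Since $\tau<2/n^2$, we have $Q\le T^{1/2}$ for small $\varepsilon$ and large $X$. Theorem 3, with $f(x)=-Dx^{1/n}$, bounds the piece by
$$\ll1+X^\varepsilon T^{(D-1)/2}\big(T^{1-k(n+1)/2}X^{k/n}\big)^{1/\kappa}.$$
The exponent of $T$ is positive, because $k/\kappa\le\frac12$. Summing over dyadic $T\ll T_0X^\varepsilon$ and using (18), we obtain
$$S^\sharp(X)=r_0X+O(X^{1-\tau+\varepsilon}).$$

**Removing the smoothing.** If $\pi'=\tilde\pi$, the coefficients are nonnegative. So, with $T_0$ held fixed,
$$S^\sharp(Xe^{-1/T_0})\le S(X)\le S^\sharp(X),$$
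and the theorem follows in this case. In general, (2) and the case just proved give
$$|S(X)-S^\sharp(X)|\le\frac12\sum_{X<m\le Xe^{1/T_0}}\big(\lambda_{\pi\times\tilde\pi}(m)+\lambda_{\pi'\times\tilde\pi'}(m)\big)\ll X^{1-\tau+\varepsilon}.\qquad∎$$
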